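\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\EffC}{\overline{Eff}}
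\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{section}

\title[Nef cones which do not occur over the algebraic numbers]{On nef cones of complex surfaces which do not occur over the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that certain blow-ups of the complex plane in $16$ points are determined by their nef cones up to an automorphism of $\CC$. In particular, there is a complex surface whose N\'eron--Severi lattice, canonical class and nef cone are not those of any surface over $\Qbar$. Furthermore, we construct a family of line bundles over $\QQ$ whose volume jumps at every algebraic value of the parameter.
\end{abstract}

\maketitle

\section{Introduction}

Every smooth complex projective variety is a fibre of a family defined over $\Qbar$, and a common way to study it is to pass to a fibre over an algebraic point. This does no harm to invariants which are constant on a Zariski open set. The Picard number, the nef cone and the volume of a line bundle are in general constant only outside a countable union of subvarieties, and such a union might contain all algebraic points. For the Picard number this never happens, by a theorem of Andr\'e \cite{And96} which was reproved $p$-adically by Maulik and Poonen \cite{MP12}. It is natural to ask whether the nef cone and the volume can likewise be preserved, or at least whether every nef cone over $\CC$ is a nef cone over $\Qbar$. To our knowledge this has been open even for surfaces. We use the following terminology.

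\begin{definition}
Two smooth projective surfaces $X$ and $Y$ over algebraically closed fields have the same \emph{numerical type} if there is an isometry of lattices $N^1(X)\to N^1(Y)$ which maps $K_X$ to $K_Y$ and $\Nef(X)$ onto $\Nef(Y)$. The numerical type of $X$ \emph{occurs over} an algebraically closed field $k$ if there is such a surface $Y$ over $k$.
\end{definition}

\begin{remark}
For a blow-up of the plane, the numerical type is determined by the Hilbert functions of the fat point schemes supported on the centres. We refer to \cite{GHM09} for the classification of these functions for at most eight points, where there are only finitely many cases.
\end{remark}

Several results point to a positive answer. For a K3 surface the nef cone is cut out of the positive cone by $(-2)$-classes, so that Andr\'e's theorem suffices. K\"uronya, Lozovanu and Maclean \cite{KLM13} prove that only countably many volume functions arise from complex varieties, as would be the case if all of them came from $\Qbar$. Cantat, D\'eserti and Xie \cite{CDX21} expect the analogous statement for degree sequences of Cremona transformations. On the other hand, the nef cone can jump along infinitely many subvarieties, and Lesieutre \cite{Les14} shows that even the nefness of one fixed $\RR$-divisor can do so. Our main result is that the answer is negative, because the nef cone can remember every algebraic relation between the moduli of a surface.

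For $s\in\CC^4$ let $I(s)\subset\QQ[u_1,\dots,u_4]$ be the ideal of polynomials vanishing at $s$. We call $s'$ a \emph{proper specialization} of $s$ if $I(s)\subsetneq I(s')$.

\begin{maintheorem}
There are a dense open subset $T\subset\mathbb{A}^4_\QQ$ and a smooth projective family $\cX\to T$, whose fibres $X_s$ are blow-ups of $\PP^2$ in $16$ distinct points, with the following properties.
\begin{enumerate}
\item[(a)] For $s\in T(\CC)$, a smooth complex projective surface has the numerical type of $X_s$ if and only if it is isomorphic to $X_{\sigma(s)}$ for a field automorphism $\sigma$ of $\CC$.
\item[(b)] The numerical type of $X_s$ occurs over an algebraically closed field $k\subset\CC$ if and only if $\trdeg_\QQ k\geq\trdeg_\QQ\QQ(s)$. In particular, it does not occur over $\Qbar$ if a coordinate of $s$ is transcendental.
\item[(c)] There are a projective bundle $\cV\to\cX$ and a line bundle $\xi$ on $\cV$, both defined over $\QQ$, such that $\vol(V_{s'},\xi)>\vol(V_s,\xi)>0$ whenever $s'\in T(\CC)$ is a proper specialization of $s\in T(\CC)$. Here $V_s$ is the fibre of $\cV\to T$ over $s$.
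\end{enumerate}
\end{maintheorem}

Thus there is no general principle which transfers a positivity statement from very general parameters to algebraic ones. Our points lie in special position, however. We do not decide whether the nef cone of the blow-up of $n$ very general points of the plane occurs over $\Qbar$ for all $n$.

The proof runs as follows. Fifteen of our points are the nodes of six lines. Their blow-up has many elliptic fibrations, and translations in these fibrations act on one of the lines by affine transformations. This mechanism is known. Lesieutre \cite{Les18} uses such a surface, and the action of its automorphisms on one of the lines, to construct a variety whose automorphism group is discrete and not finitely generated. Dinh and Oguiso \cite{DO19} use translations on Kummer surfaces for the same purpose, and Oguiso \cite{Ogu20} uses a transcendental multiplier in positive characteristic. We observe that all four moduli of the six lines occur as multipliers. Hence for every integer polynomial $P$ there is an automorphism which shifts the line by a fixed nonzero multiple of $P(s)$. It moves a certain $(-1)$-curve through the sixteenth point to a curve which contains this point exactly if $P(s)=0$. We then show that both the class of this curve and the incidence can be read off from the nef cone. Finally, we add up the resulting jumps of $h^0$ on a projective bundle, in the manner of Cutkosky \cite{Cut86}.

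Our method is limited by the number of moduli of six lines. We do not know whether there are numerical types of surfaces which require an arbitrarily large transcendence degree, and we do not claim that $16$ is the least possible number of points.

In Section \ref{sec:examples} we write down a one-parameter family, restate the result for fat points and give examples with ample canonical class.

\section{Preliminaries and notation}

Unless otherwise stated, we work over $\CC$. Our notation for cones and volumes follows \cite{Laz04}.

\subsection*{Cones of divisors on a surface}

For a smooth projective surface $X$, let $N^1(X)$ be the lattice of divisors modulo numerical equivalence. The nef cone $\Nef(X)$ and the pseudoeffective cone $\EffC(X)$ in $N^1(X)_\RR$ are dual under the intersection form, so each of them determines the other. The lattice and the cones do not change under an extension of algebraically closed ground fields. A \emph{negative curve} is an irreducible curve of negative self-intersection.

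\begin{lemma}\label{lem:extremal}
The class of a negative curve spans an extremal ray of $\EffC(X)$. Conversely, if a class $D\in N^1(X)$ with $D^2<0$ spans an extremal ray of $\EffC(X)$, then this ray contains the class of a negative curve.
\end{lemma}

\begin{proof}
The first statement is \cite[Lemma 1.22]{KM98}. For the second, $D$ is not nef, so the negative part of its Zariski decomposition is nonzero. By extremality, every component of the negative part lies on the ray spanned by $D$.
\end{proof}

\subsection*{Sixteen points on six lines}

Let $(x:y:z)$ be coordinates on $\PP^2$. For $s=(s_1,\dots,s_4)$ we consider the lines
\begin{equation}\label{eq:lines}
\begin{aligned}
\ell_0&=\{y=0\}, & \ell_1&=\{z=0\}, & \ell_2&=\{x=0\},\\
\ell_3&=\{x+y=z\},\quad & \ell_4&=\{x+s_3y=s_1z\},\quad & \ell_5&=\{x+s_4y=s_2z\}.
\end{aligned}
\end{equation}
Six lines are \emph{in general position} if no three of them have a common point. In this case their \emph{nodes} $p_{ij}=\ell_i\cap\ell_j$ are $15$ distinct points. Any six ordered lines in general position take the form \eqref{eq:lines} after a projective transformation. Indeed, the first four can be normalized as above, and the last two do not contain $p_{01}=(1:0:0)$.

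We use the coordinate $x/z$ on $\ell_0$ and denote it simply by $x$. The nodes $p_{01},\dots,p_{05}$ are the points $\infty,0,1,s_1,s_2$. The line through $p_{23}=(0:1:1)$ and $p_{14}=(-s_3:1:0)$ is
$$
\delta=\{x+s_3y=s_3z\},
$$
and it meets $\ell_0$ in the point $q$ with coordinate $s_3$. In the same way, the line through $p_{23}$ and $p_{15}$ meets $\ell_0$ in the point $s_4$.

\begin{assumption}\label{ass:T}
From now on $s$ lies in the open set $T\subset\mathbb{A}^4_\QQ$ where $0,1,s_1,s_2,s_3,s_4$ are pairwise distinct and
$$
s_1s_4\neq s_2s_3,\qquad (s_1-1)(s_4-1)\neq(s_2-1)(s_3-1).
$$
\end{assumption}

\begin{remark}\label{rem:T}
The lines \eqref{eq:lines} are in general position if and only if all minors, of all sizes, of
$$
\begin{pmatrix}1&1&1\\ 1&s_3&s_1\\ 1&s_4&s_2\end{pmatrix}
$$
are nonzero. These are the conditions of Assumption \ref{ass:T} apart from $s_2\neq s_3$ and $s_1\neq s_4$. Hence $s\in T$ if and only if the six lines are in general position and neither of the triples $\{p_{05},p_{14},p_{23}\}$ and $\{p_{04},p_{15},p_{23}\}$ is collinear. For $s\in T$ the point $q$ is not a node.
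\end{remark}

Let $Z_s$ be the blow-up of $\PP^2$ in the $15$ nodes, and let $X_s$ be the blow-up of $Z_s$ in $q$. The surfaces $X_s$ are the fibres of the blow-up $\cX\to T$ of $\PP^2\times T$ along $16$ disjoint sections. We write $H$ for the class of a line, $E_{ij}$ for the exceptional class over $p_{ij}$ and $E$ for the one over $q$. These classes identify $\Pic(X_s)=N^1(X_s)$ with a lattice $\Lambda$ of rank $17$ which does not depend on $s$. They identify $\Pic(Z_s)$ with the sublattice $\Lambda_0=E^\perp$. All cones are compared by means of these identifications. Note that
\begin{equation}\label{eq:slice}
\Nef(Z_s)=\Nef(X_s)\cap(\Lambda_0)_\RR.
\end{equation}
Let $L_0,\dots,L_5$ and $\Delta$ be the strict transforms of $\ell_0,\dots,\ell_5$ and $\delta$ on $Z_s$. We keep the coordinate $x$ on $L_0\cong\ell_0$.

\begin{definition}
A \emph{plane model} of $Z_s$ is a morphism $\pi\colon Z_s\to\PP^2$ which maps $L_0,\dots,L_5$ to six lines in general position and which is the blow-up of their nodes. We denote its exceptional curves by $E^\pi_{ij}$. Its \emph{marked points} are the points $x_i^\pi=L_0\cap E^\pi_{0i}$ for $1\leq i\leq 5$.
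\end{definition}

\begin{lemma}\label{lem:models}
The surface $Z_s$ has plane models $\pi,\pi',\pi''$ with marked points
$$
(\infty,0,1,s_1,s_2),\qquad(\infty,0,1,s_1,s_3),\qquad(\infty,0,1,s_4,s_2),
$$
respectively, such that the classes of their exceptional curves in $\Lambda_0$ do not depend on $s$. Moreover, $\Delta$ is a $(-1)$-curve which meets $L_0$ only in $q$.
\end{lemma}

\begin{proof}
Let $\pi$ be the given blow-up. By Remark \ref{rem:T}, the points $p_{05},p_{14},p_{23}$ are the vertices of a triangle. Each $\ell_i$ contains exactly one vertex, so no side of the triangle is one of the $\ell_i$. A side meets the four lines through its two vertices in these vertices only. The only other node which it could contain is therefore the third vertex. Hence the remaining twelve nodes lie on no side. As $\delta$ is a side, this proves the last statement.

The quadratic transformation attached to the triangle blows up the vertices and contracts the sides. It maps each $\ell_i$ to a line, and it is an isomorphism near the twelve remaining nodes. The two lines through a vertex both meet the opposite side, so their images meet in the point to which this side is contracted. Thus the six image lines have $15$ distinct nodes, and the induced morphism $\pi'\colon Z_s\to\PP^2$ is the blow-up of these nodes. Its exceptional classes are
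$$
H-E_{14}-E_{23},\qquad H-E_{05}-E_{23},\qquad H-E_{05}-E_{14}
$$
and the twelve remaining $E_{ij}$. We have $E^{\pi'}_{05}=\Delta$, so the fifth marked point becomes $s_3$ and the others are unchanged. The model $\pi''$ is obtained in the same way from the triangle $p_{04},p_{15},p_{23}$.
\end{proof}

\subsection*{Translations in elliptic fibrations}

We recall some standard facts (see \cite[Chapters III and IV]{Sil94}). Let $W\to\PP^1$ be a relatively minimal elliptic surface with a zero section $O$. Translation by a section on the generic fibre extends to an automorphism of $W$ over $\PP^1$. The smooth locus of $W\to\PP^1$ is a group scheme, and the automorphism acts on each of its fibres as a translation. For a fibre of type $I_n$ the identity component is the multiplicative group.

Part (a) of the next proposition is the type of construction used in \cite{Les18,DO19}. Part (b) will allow us to compare two fibres of $\cX\to T$.

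\begin{proposition}\label{prop:translation}
Let $\rho$ be one of the models $\pi,\pi',\pi''$, and write $\{1,\dots,5\}=\{i,j,k,l,m\}$.
\begin{enumerate}
\item[(a)] There is an automorphism $g$ of $Z_s$ with $g(L_0)=L_0$ which fixes $x^\rho_i$ and $x^\rho_j$ and maps $x^\rho_k$ to $x^\rho_l$.
\item[(b)] For fixed $\rho$ and $i,j,k,l$, the automorphism $g$ can be chosen so that the isometry $g_*$ of $\Lambda_0$ depends on $s$ only through the cone $\Nef(Z_s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The plane cubics $\rho(L_0+L_i+L_j)$ and $\rho(L_k+L_l+L_m)$ meet transversally in nine of the nodes. Let $W$ be the blow-up of the plane in these nine points. The pencil spanned by the two cubics defines an elliptic fibration $W\to\PP^1$ with fibre class $-K_W$, so the fibration is relatively minimal. The nine exceptional curves are sections, and the two cubics give two fibres of type $I_3$. The morphism $Z_s\to W$ is the blow-up of the six singular points of these two fibres.

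Let $O$ and $S$ be the sections given by $E^\rho_{0k}$ and $E^\rho_{0l}$. We take $O$ as the zero section and let $g$ be the translation by $S$. It preserves every fibre. Hence it permutes the six singular points and lifts to $Z_s$. The sections $O$ and $S$ meet the first $I_3$ fibre in the points $x^\rho_k$ and $x^\rho_l$ of $L_0$. So the identity component of this fibre is $L_0\setminus\{x^\rho_i,x^\rho_j\}\cong\CC^*$, with neutral element $x^\rho_k$, and $g$ acts on it as the multiplication by $x^\rho_l$. This proves (a).

(b) We identify $\Pic(W)$ with the orthogonal complement in $\Lambda_0$ of the six exceptional classes of $Z_s\to W$. By Lemma \ref{lem:models}, this sublattice does not depend on $s$. Neither do $K_W$, the classes of the nine exceptional sections, or the classes of the components of the two $I_3$ fibres. Furthermore, $\Nef(W)=\Nef(Z_s)\cap\Pic(W)_\RR$.

By adjunction, the negative curves on $W$ are the sections, which have square $-1$, and the components of reducible fibres, which have square $-2$. Their classes are primitive. By Lemma \ref{lem:extremal}, they are exactly the primitive classes of negative square which span extremal rays of $\EffC(W)$. Thus $\Nef(Z_s)$ determines the set of classes of sections. It also determines the subgroup $N\subset\Pic(W)$ generated by the curves in fibres, since $N$ is generated by $K_W$ and the $(-2)$-curves.

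The quotient $\Pic(W)/N$ is the Picard group of the generic fibre. This fibre has genus one, so distinct sections have distinct classes modulo $N$. For any section $\Sigma$, the curve $g(\Sigma)$ is therefore the unique section with
$$
g(\Sigma)\equiv\Sigma+S-O \pmod N.
$$
Hence $\Nef(Z_s)$ determines $g_*$ on the nine exceptional sections. Together with $K_W=g_*K_W$ these span $\Pic(W)_\QQ$, so $g_*$ is determined on $\Pic(W)$. In particular, we know how $g$ permutes the components of the two $I_3$ fibres. This tells us how it permutes their six singular points, and so $g_*$ is determined on all of $\Lambda_0$.
\end{proof}

\section{Recovering the parameters from the nef cone}

We first attach an automorphism of $Z_s$ to every integer polynomial in four variables.

\begin{lemma}\label{lem:words}
For every $P\in\ZZ[u_1,\dots,u_4]$ and every $s\in T(\CC)$ there is an automorphism $g_P$ of $Z_s$ which preserves $L_0$ and acts on it by
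$$
x\longmapsto x+s_1(s_1-1)P(s).
$$
It can be chosen so that, for fixed $P$, the isometry $(g_P)_*$ of $\Lambda_0$ depends only on $\Nef(Z_s)$.
\end{lemma}

\begin{proof}
Each $s_\nu$ is a marked point of one of the three models in Lemma \ref{lem:models}, and $\infty,0,1$ are marked points of all of them. So Proposition \ref{prop:translation} gives automorphisms $a_1,\dots,a_4$ such that $a_\nu$ fixes $\infty$ and $0$ and maps $1$ to $s_\nu$. It also gives an automorphism $b$ which fixes $\infty$ and $1$ and maps $0$ to $s_1$. On $L_0$ we have
$$
a_\nu(x)=s_\nu x \quad\text{and}\quad b(x)=(1-s_1)x+s_1.
$$
We compute
$$
a_1b(x)=s_1(1-s_1)x+s_1^2 \quad\text{and}\quad ba_1(x)=s_1(1-s_1)x+s_1.
$$
Thus $\tau=(a_1b)(ba_1)^{-1}$ acts on $L_0$ by $x\mapsto x+c$, where $c=s_1(s_1-1)$. For a multi-index $\alpha$ we put $a^\alpha=a_1^{\alpha_1}\cdots a_4^{\alpha_4}$. Then $a^\alpha\tau(a^\alpha)^{-1}$ acts by $x\mapsto x+cs^\alpha$. For $P=\sum_\alpha n_\alpha u^\alpha$ we set
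$$
g_P=\prod_\alpha a^\alpha\,\tau^{n_\alpha}\,(a^\alpha)^{-1},
$$
with the factors in lexicographic order. This automorphism acts on $L_0$ as required. It is a word in $a_1,\dots,a_4,b$ which does not depend on $s$, so the last statement follows from Proposition \ref{prop:translation}(b).
\end{proof}

\begin{lemma}\label{lem:test}
Let $R_P\in\Lambda_0$ be the class of the curve $g_P(\Delta)\subset Z_s$. Then
$$
P(s)=0\quad\Longleftrightarrow\quad R_P-E\in\EffC(X_s).
$$
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:models} and \ref{lem:words}, the curve $g_P(\Delta)$ is a $(-1)$-curve which meets $L_0$ only in the point $s_3+s_1(s_1-1)P(s)$. The point $q$ lies on $L_0$ and has coordinate $s_3$, and $s_1(s_1-1)\neq0$ by Assumption \ref{ass:T}. Hence $g_P(\Delta)$ contains $q$ if and only if $P(s)=0$.

If it contains $q$, then its strict transform on $X_s$ has class $R_P-E$. If it does not, then $R_P$ is the class of a $(-1)$-curve on $X_s$, and so it spans an extremal ray of $\EffC(X_s)$ by Lemma \ref{lem:extremal}. Now $R_P=(R_P-E)+E$, where $E$ is effective and not proportional to $R_P$. Thus $R_P-E$ is not pseudoeffective.
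\end{proof}

\begin{corollary}\label{cor:torelli}
For $s,s'\in T(\CC)$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Nef(X_s)=\Nef(X_{s'})$ in $\Lambda_\RR$;
\item[(ii)] $I(s)=I(s')$;
\item[(iii)] $s'=\sigma(s)$ for some $\sigma\in\Aut(\CC)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (i). Then $\Nef(Z_s)=\Nef(Z_{s'})$ by \eqref{eq:slice}. By Lemma \ref{lem:words}, the class
$$
R_P=(g_P)_*(H-E_{14}-E_{23})
$$
is the same for $s$ and for $s'$, for every integer polynomial $P$. We also have $\EffC(X_s)=\EffC(X_{s'})$ by duality. Lemma \ref{lem:test} shows that $P(s)=0$ if and only if $P(s')=0$, which is (ii).

If (ii) holds, there is an isomorphism of fields $\QQ(s)\to\QQ(s')$ mapping $s$ to $s'$. An isomorphism between finitely generated subfields of $\CC$ extends to an automorphism of $\CC$, and we get (iii). Finally, if (iii) holds, then $X_{s'}$ is the base change of $X_s$ along $\sigma$. This base change respects the basis of $\Lambda$ and the effectivity of classes, so (i) follows.
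\end{proof}

Next we show that the numerical type of $X_s$ is not attained outside of our family.

\begin{lemma}\label{lem:recognition}
Let $s\in T(\CC)$, and let $Y$ be a smooth projective surface over an algebraically closed field $k\subset\CC$ with the numerical type of $X_s$. Then $Y\cong X_{s'}$ for a point $s'\in T(k)$ with $\Nef(X_{s'})=\Nef(X_s)$ in $\Lambda_\RR$.
\end{lemma}

\begin{proof}
We identify $N^1(Y)$ with $\Lambda$ by an isometry which respects the canonical classes and the nef cones, and hence the pseudoeffective cones. By Lemma \ref{lem:extremal}, a positive multiple of each of the sixteen classes $E_{ij}$ and $E$ is the class of a negative curve on $Y$. This curve is negative on $K_Y$. So it is a $(-1)$-curve, and the multiple is one. The sixteen curves are disjoint, and we contract them. The result is a smooth surface of Picard number one whose anticanonical class is $3H$, where $H$ is nef and $H^2=1$. It is a del Pezzo surface of degree nine, that is, $\PP^2_k$. Thus $Y$ is the blow-up of $\PP^2_k$ in sixteen distinct points $p'_{ij}$ and $q'$, compatibly with the basis of $\Lambda$.

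Consider three of the points, with exceptional classes $F_1,F_2,F_3$. If they are collinear, then $H-F_1-F_2-F_3$ is effective. If they are not, then $2H-F_1-F_2-F_3$ is nef, and it has intersection $-1$ with $H-F_1-F_2-F_3$, so the latter class is not pseudoeffective. The same holds on $X_s$. Hence the points $p'_{ij},q'$ have the same collinear triples as the points $p_{ij},q$.

It follows that for each $i$ the five points $p'_{ij}$ lie on a line $\ell'_i$. These six lines are distinct because $p'_{ij},p'_{il},p'_{jl}$ are not collinear for distinct $i,j,l$. They are in general position because their nodes $p'_{ij}$ are distinct. After a projective transformation over $k$ they are the lines \eqref{eq:lines} for some $s'\in k^4$, and $s'\in T$ by Remark \ref{rem:T}. Finally, $q'$ lies on $\ell'_0$ and is collinear with $p'_{14}$ and $p'_{23}$, so it is the point with coordinate $s'_3$. Thus $Y\cong X_{s'}$, compatibly with the basis of $\Lambda$.
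\end{proof}

\begin{theorem}[$\Rightarrow$ Main Theorem (a) and (b)]\label{thm:type}
Let $s\in T(\CC)$, and let $k\subset\CC$ be algebraically closed. Up to isomorphism, the smooth projective surfaces over $k$ with the numerical type of $X_s$ are exactly the surfaces $X_{\iota(s)}$, where $\iota$ runs through the embeddings of $\QQ(s)$ into $k$.
\end{theorem}

\begin{proof}
The points $\iota(s)$ are exactly the points $s'\in T(k)$ with $I(s')=I(s)$. So the claim follows from Lemma \ref{lem:recognition} and Corollary \ref{cor:torelli}.
\end{proof}

For $k=\CC$ this is part (a) of the Main Theorem. Part (b) follows because $\QQ(s)$ embeds into $k$ if and only if $\trdeg_\QQ\QQ(s)\leq\trdeg_\QQ k$.

We turn to volumes. Every $D\in\Lambda$ is the class of a line bundle on $\cX$ which is defined over $\QQ$. If $s'$ is a proper specialization of $s$, then the semicontinuity theorem on the $\QQ$-scheme $T$ gives
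\begin{equation}\label{eq:semicont}
h^0(X_{s'},D)\geq h^0(X_s,D)\quad\text{for all }D\in\Lambda.
\end{equation}

\begin{corollary}\label{cor:jump}
If $s'\in T(\CC)$ is a proper specialization of $s\in T(\CC)$, then there is a class in $\Lambda$ which is ample on $X_s$ and not nef on $X_{s'}$.
\end{corollary}

\begin{proof}
By \eqref{eq:semicont} and duality we have $\Nef(X_{s'})\subset\Nef(X_s)$, and the inclusion is strict by Corollary \ref{cor:torelli}. The claim follows since $\Nef(X_{s'})$ is closed and the rational ample classes are dense in $\Nef(X_s)$.
\end{proof}

The class in Corollary \ref{cor:jump} depends on $s$ and $s'$. To obtain a single line bundle, we rename the exceptional classes $F_1,\dots,F_{16}$ and put
$$
\cV=\PP\Big(\cO_\cX(H)\oplus\bigoplus_{i=1}^{16}\cO_\cX(H-4F_i)\Big),\qquad \xi=\cO_\cV(1),
$$
where $\PP$ denotes the bundle of one-dimensional quotients. The fibres $V_s$ are smooth rational varieties of dimension $18$, and
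\begin{equation}\label{eq:sum}
h^0(V_s,m\xi)=\sum_{n}h^0\Big(X_s,\,mH-4\sum_i n_iF_i\Big),
\end{equation}
where $n$ runs through the vectors in $\ZZ_{\geq0}^{16}$ with $\sum n_i\leq m$. Recall that $\vol(V_s,\xi)$ is the upper limit of $18!\,h^0(V_s,m\xi)/m^{18}$.

\begin{theorem}[$\Rightarrow$ Main Theorem (c)]\label{thm:volume}
If $s'\in T(\CC)$ is a proper specialization of $s\in T(\CC)$, then $\vol(V_{s'},\xi)>\vol(V_s,\xi)>0$.
\end{theorem}

\begin{proof}
For $\mu\in\RR^{16}$ let $A_\mu=H-\sum\mu_iF_i$. Every ample class on $X_s$ is a positive multiple of some $A_\mu$. If $A_\mu$ is ample, then $\mu_i>0$ and $\sum\mu_i^2<1$, and hence $\sum\mu_i<4$. By Corollary \ref{cor:jump} there are an irreducible curve $\Gamma\subset X_{s'}$, a closed ball $U\subset\RR^{16}$ of positive radius and a constant $\beta>0$ such that
$$
A_\mu\text{ is ample on }X_s\quad\text{and}\quad A_\mu\cdot\Gamma\leq-\beta\qquad\text{for all }\mu\in U.
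$$
Let $\mathcal{D}_m$ be the set of classes $D=mA_{4n/m}$ with $n\in\ZZ^{16}$ and $4n/m\in U$. All of them occur in the sum \eqref{eq:sum}. There is a constant $C_1>0$ such that $|\mathcal{D}_m|\geq C_1m^{16}$ for large $m$.

Write $K\in\Lambda$ for the canonical class and $\chi(D)=1+\frac12D\cdot(D-K)$. As $U$ is compact, $D-K$ is ample on $X_s$ for all large $m$ and all $D\in\mathcal{D}_m$. By Kodaira vanishing,
\begin{equation}\label{eq:generic}
h^0(X_s,D)=\chi(D)\geq C_2m^2
\end{equation}
with a constant $C_2>0$. Together with \eqref{eq:sum} this shows that $\vol(V_s,\xi)>0$.

Now choose $\varepsilon>0$ with $\varepsilon(H\cdot\Gamma)\leq1$ and $\varepsilon|\Gamma^2|\leq\beta$, and put $r=\lfloor\varepsilon m\rfloor$. For $D\in\mathcal{D}_m$ we have $H\cdot(K-D+r\Gamma)\leq-3$, so $h^2(X_{s'},D-r\Gamma)=0$ by Serre duality. Since $\Gamma$ is effective on $X_{s'}$, the Riemann--Roch theorem gives
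\begin{align*}
h^0(X_{s'},D)\geq\chi(D-r\Gamma)&=\chi(D)-r\,D\cdot\Gamma+\frac{r^2}{2}\,\Gamma^2+\frac r2\,K\cdot\Gamma\\
&\geq\chi(D)+\frac r2\,(m\beta+K\cdot\Gamma).
\end{align*}
By \eqref{eq:generic} we obtain $h^0(X_{s'},D)\geq h^0(X_s,D)+\frac13\varepsilon\beta m^2$ for large $m$ and all $D\in\mathcal{D}_m$. For the other terms of \eqref{eq:sum} we use \eqref{eq:semicont}. Hence
$$
h^0(V_{s'},m\xi)\geq h^0(V_s,m\xi)+\tfrac13C_1\varepsilon\beta\,m^{18}
$$
for all large $m$, and the theorem follows.
\end{proof}

\section{Examples}\label{sec:examples}

We begin with the simplest case of the Main Theorem, in which the jumping locus is precisely the set of algebraic points of a curve.

\begin{example}[A one-parameter family]\label{ex:curve}
Let $s=(t,2,3,4)$. By Assumption \ref{ass:T}, this point lies in $T$ exactly for $t$ in
$$
T_0=\mathbb{A}^1_\QQ\setminus\left\{0,\,1,\,\tfrac32,\,\tfrac53,\,2,\,3,\,4\right\}.
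$$
The corresponding surface $X_t$ is the blow-up of $\PP^2$ in the point $(3:0:1)$ and in the $15$ singular points of the curve
$$
xyz\,(x+y-z)(x+3y-tz)(x+4y-2z)=0.
$$
By Corollary \ref{cor:torelli}, all transcendental values of $t$ give the same nef cone. Every algebraic value gives a strictly smaller cone by Corollary \ref{cor:jump} and its proof, and two algebraic values give the same cone exactly if they have the same minimal polynomial. Likewise, $\vol(V_t,\xi)$ takes one value $v$ for all transcendental $t$, and $\vol(V_t,\xi)>v$ for all $t\in T_0(\Qbar)$ by Theorem \ref{thm:volume}. The Picard number is constant throughout the family.
\end{example}

\begin{example}[Fat points]
Let $z_1,\dots,z_{16}$ be the centres of $X_s\to\PP^2$. Suppose that $z'_1,\dots,z'_{16}$ are distinct points of the plane such that the fat point schemes $\sum m_iz_i$ and $\sum m_iz'_i$ have the same Hilbert function for all multiplicities $m_i\geq0$. Then the same classes are effective on the two blow-ups, so the nef cones agree. By the proof of Lemma \ref{lem:recognition} and by Corollary \ref{cor:torelli}, the tuple $(z'_i)$ arises from $(z_i)$ by an automorphism of $\CC$ followed by a projective transformation.

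In particular, for the points of Example \ref{ex:curve} with transcendental $t$, no sixteen points with algebraic coordinates have the same Hilbert functions. In contrast, any finite number of these functions is reproduced by all but finitely many algebraic values of $t$, by semicontinuity.
\end{example}

\begin{example}[Prescribed fields]
Let $F\subset\CC$ be a finitely generated field of transcendence degree at most three. By the primitive element theorem, $F=\QQ(w)$ for some $w\in\CC^4$. The set $w+\ZZ^4$ is Zariski dense, so it contains a point $s\in T(\CC)$, and $\QQ(s)=F$. Lemmas \ref{lem:words} and \ref{lem:test} recover the ideal $I(s)$, and with it the field $F$, from the cone $\Nef(X_s)\subset\Lambda_\RR$. If instead $s_1,\dots,s_4$ are algebraically independent, then the numerical type of $X_s$ occurs over no algebraically closed subfield of $\CC$ of transcendence degree less than four.
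\end{example}

\begin{example}[Ample canonical class]
Consider the generic fibre of the family in Example \ref{ex:curve}, a surface over $\QQ(t)$. We choose $A\in\Lambda$ such that $A$ and $K+A$ are very ample on it, and a smooth curve in $|2A|$. Over a dense open subset $T_1\subset T_0$, the double covers branched along this curve form a smooth projective family of surfaces $Y_t\to X_t$, defined over $\QQ$, with ample canonical class. A finite surjective morphism preserves and reflects both ampleness and nefness. So by Corollary \ref{cor:jump}, for every $t'\in T_1(\Qbar)$ there is a line bundle on the family which is ample on all transcendental fibres and not nef on $Y_{t'}$. Thus the nef cone can jump at every algebraic fibre for surfaces of general type as well.
\end{example}

\begin{thebibliography}{GHM09}

\bibitem[And96]{And96}
Yves Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 5--49.

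\bibitem[CDX21]{CDX21}
Serge Cantat, Julie D\'eserti, and Junyi Xie, \emph{Three chapters on Cremona groups}, Indiana Univ. Math. J. \textbf{70} (2021); arXiv:2007.13841.

\bibitem[Cut86]{Cut86}
Steven Dale Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[DO19]{DO19}
Tien-Cuong Dinh and Keiji Oguiso, \emph{A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. \textbf{168} (2019), 941--966.

\bibitem[GHM09]{GHM09}
Anthony V. Geramita, Brian Harbourne, and Juan Migliore, \emph{Classifying Hilbert functions of fat point subschemes in $\PP^2$}, Collect. Math. \textbf{60} (2009), 159--192.

\bibitem[KLM13]{KLM13}
Alex K\"uronya, Victor Lozovanu, and Catriona Maclean, \emph{Volume functions of linear series}, Math. Ann. \textbf{356} (2013), 635--652.

\bibitem[KM98]{KM98}
J\'anos Koll\'ar and Shigefumi Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol. 134, Cambridge University Press, 1998.

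\bibitem[Laz04]{Laz04}
Robert Lazarsfeld, \emph{Positivity in algebraic geometry. I}, Ergebnisse der Mathematik und ihrer Grenzgebiete, 3. Folge, vol. 48, Springer, 2004.

\bibitem[Les14]{Les14}
John Lesieutre, \emph{The diminished base locus is not always closed}, Compos. Math. \textbf{150} (2014), 1729--1741.

\bibitem[Les18]{Les18}
\bysame, \emph{A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. \textbf{212} (2018), 189--211.

\bibitem[MP12]{MP12}
Davesh Maulik and Bjorn Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206.

\bibitem[Ogu20]{Ogu20}
Keiji Oguiso, \emph{A surface in odd characteristic with discrete and non-finitely generated automorphism group}, Adv. Math. \textbf{375} (2020), 107397.

\bibitem[Sil94]{Sil94}
Joseph H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Mathematics, vol. 151, Springer, 1994.

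\end{thebibliography}

\end{document}
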